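\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathfrak{p}}
\let\bar\overline
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\numberwithin{equation}{section}

\begin{document}

\title[From K3 surfaces to Fano varieties]{The Brauer--Manin obstruction: from K3 surfaces to del Pezzo surfaces and Fano threefolds}
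\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field. We show that Skorobogatov's conjecture on rational points of K3 surfaces over $K$ implies Colliot-Th\'el\`ene's conjecture for every del Pezzo surface and every smooth Fano threefold over $K$. The implication rests on two unconditional theorems, which describe the Brauer--Manin set of such a variety in terms of K3 surfaces mapping to it. As an application, Skorobogatov's conjecture implies the Hasse principle and weak approximation for all smooth cubic and quartic hypersurfaces of dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $V$ be a smooth, projective, geometrically integral variety over $K$. Class field theory places the rational points of $V$ inside the \emph{Brauer--Manin set} $V(\A)^{\Br}$, which consists of the adelic points orthogonal to $\Br V$. We are concerned with the property
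\begin{equation}\label{eq:BM}
V(K) \text{ is dense in } V(\A)^{\Br}.
\end{equation}
Colliot-Th\'el\`ene \cite{CT} conjectured that \eqref{eq:BM} holds when $V$ is rationally connected; for surfaces this goes back to his work with Sansuc \cite{CTS}. Cubic surfaces and quartic threefolds are the classical test cases. Skorobogatov \cite{Sko09} conjectured that \eqref{eq:BM} holds when $V$ is a K3 surface.

No variety belongs to both classes, but they are geometrically related. A del Pezzo surface has double covers which are K3 surfaces, and a Fano threefold is swept out by anticanonical K3 surfaces. One may therefore ask whether the second conjecture implies the first for these varieties. The difficulty is that a K3 surface $X$ has geometric Brauer group $(\Q/\Z)^{22-\rho}$, where $\rho \le 20$. For each prime $\ell$, it may carry $\ell$-torsion classes that are absent from the Fano variety, and any one of them may create a new obstruction. All primes must be controlled at once. Our main result answers the question affirmatively.

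\medskip
\noindent\textbf{Theorem \ref{thm:main}.}
\textit{If every K3 surface over $K$ satisfies \eqref{eq:BM}, then so does every del Pezzo surface over $K$ and every smooth Fano threefold over $K$.}
\medskip

We prove neither conjecture. What we prove unconditionally is that the relevant Brauer--Manin sets can be recovered from those of K3 surfaces. For a del Pezzo surface, the quadratic twists of a single K3 surface are enough.

\medskip
\noindent\textbf{Theorem \ref{thm:dP}.}
\textit{Let $Y$ be a del Pezzo surface over $K$. There is a section $s$ of $\omega_Y^{-2}$ with smooth zero locus such that the K3 double covers $\pi_c : X_c \to Y$ given by $w^2 = cs$ satisfy
\[
Y(\A)^{\Br} = \overline{\bigcup_{c \in K^\times} \pi_c\big(X_c(\A)^{\Br}\big)}.
\]}

The proof takes $c$ to have a simple zero at two auxiliary primes. Inertia at these primes acts on cohomology as the covering involution. A new Brauer class would then give a rational $2$-torsion point on the Jacobian of the branch curve (Lemma \ref{lem:involution}), and Hilbert's irreducibility theorem provides a branch curve without one (Lemma \ref{lem:branch}).

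\medskip
\noindent\textbf{Theorem \ref{thm:fano}.}
\textit{Let $Y$ be a smooth Fano threefold over $K$ such that $|{-K_Y}|$ has no base points. There is a pencil $(X_t)_{t \in \P^1}$ in $|{-K_Y}|$, defined over $K$, such that
\[
Y(\A)^{\Br} = \overline{\bigcup_{t \in U(K)} X_t(\A)^{\Br}},
\]
where $U \subset \P^1$ parametrizes the smooth members.}
\medskip

Here there is nothing to twist. Instead we find a monodromy transformation that fixes no nonzero vanishing class (Lemma \ref{lem:free}) and realize it, modulo a prime, as a Frobenius element. Two congruence conditions on $t$ then bound the order of every new cohomology class (Lemma \ref{lem:exponent}). What remains concerns a finite group and is settled by Hilbert's irreducibility theorem. This combination of reduction at an auxiliary prime with Hilbert irreducibility is used by Olechnowicz \cite{Ole} for rational preperiodic points. Zywina \cite{Zyw} likewise separates small and large primes in studying Galois images of abelian varieties.

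The closest earlier work is Harari's fibration theorem \cite{Har94,Har97}, which builds on Skorobogatov's \cite{Sko90}; our treatment of local points is the standard one from those papers. Harari's specialization theorem for Brauer groups, also proved in \cite[Proposition 4.1]{HW}, needs the fibres to have $H^2(\mathcal{O}) = 0$ and so excludes K3 surfaces. Without that hypothesis, Cadoret and Charles \cite{CC} control the $\ell$-primary part of the Brauer group in one-parameter families. In characteristic zero, the weak Lefschetz theorem of Li and Qin \cite[Theorem 1.8 and the remarks after it]{LQ} also treats finitely many primes at a time. For the diagonal K3 surfaces of degree two, Gvirtz, Loughran and Nakahara \cite{GLN} treat all primes by means of complex multiplication. Finally, Morgan and Skorobogatov \cite{MS} pass from Kummer surfaces to certain del Pezzo surfaces of degree four with trivial Brauer group, assuming the finiteness of Tate--Shafarevich groups. We know of no earlier result deriving \eqref{eq:BM} for arbitrary cubic surfaces or quartic threefolds from the K3 case.

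Our construction needs a smooth curve in $|{-2K_Y}|$, which a general conic bundle with many singular fibres does not have. This leaves the following problem.

\begin{q}
Does Skorobogatov's conjecture imply \eqref{eq:BM} for every geometrically rational surface?
\end{q}

Section \ref{sec:background} fixes notation and reduces both approximation theorems to statements about Galois-invariant cohomology. Section \ref{sec:pencils} constructs the pencils we need and describes their monodromy. Sections \ref{sec:covers} and \ref{sec:special} prove Theorems \ref{thm:dP} and \ref{thm:fano}. Section \ref{sec:points} deduces Theorem \ref{thm:main} and applies it to complete intersections (Corollary \ref{cor:ci}).

\section{Background}\label{sec:background}

We fix an embedding $\bar K \subset \C$ and put $G = \Gal(\bar K/K)$. Unless stated otherwise, a variety is smooth, projective and geometrically integral. We write $\bar V$ for $V \times_K \bar K$. Homology groups are those of the complex points, with integer coefficients.

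\subsection{Brauer--Manin sets}

A \emph{box} in $V(\A) = \prod_v V(K_v)$ is a nonempty set of the form
\[
W = \prod_{v \in S} W_v \times \prod_{v \notin S} V(K_v),
\]
where $S$ is a finite set of places and each $W_v \subseteq V(K_v)$ is open. We are free to enlarge $S$. By the implicit function theorem, each $W_v$ is Zariski dense.

The set $V(\A)^{\Br}$ is closed and functorial in $V$. It is also open if $\Br V$ is finite modulo constant classes. This holds when $V$ is Fano, because then $\Pic \bar V$ is free of finite rank and $\Br \bar V$ is finite.

Call a morphism $f : X \to Y$ \emph{Brauer-surjective} if $f^* : \Br Y \to \Br X$ is onto.

\begin{lem}\label{lem:box}
Let $Y$ be a Fano variety and let $f_i : X_i \to Y$ be a collection of morphisms. Suppose every box in $Y(\A)$ meets $f_i(X_i(\A))$ for some Brauer-surjective $f_i$. Then $Y(\A)^{\Br}$ is the closure of $\bigcup_i f_i(X_i(\A)^{\Br})$.
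\end{lem}

\begin{proof}
The closure lies in $Y(\A)^{\Br}$ by functoriality. As $Y(\A)^{\Br}$ is open, it remains to show that the union meets each box $W \subseteq Y(\A)^{\Br}$. Choose a Brauer-surjective $f_i$ and $Q \in X_i(\A)$ with $f_i(Q) \in W$. Then $Q$ is orthogonal to $f_i^* \Br Y = \Br X_i$.
\end{proof}

\subsection{Invariant classes}

For a variety $V$, put
\[
H(V) = H^2(\bar V, \Q/\Z(1)).
\]
This is a $G$-module whose underlying group is $\Hom(H_2(V), \Q/\Z)$. Fano varieties and K3 surfaces are geometrically simply connected, so the next lemma applies to them.

\begin{lem}\label{lem:HS}
Let $f : X \to Y$ be a morphism of geometrically simply connected varieties. Suppose that $f^* : H(Y) \to H(X)$ is injective and that its image contains $H(X)^G$. Then $f$ is Brauer-surjective.
\end{lem}

\begin{proof}
For $V = X$ or $Y$ we have $H^1(\bar V, \Q/\Z(1)) = 0$. The Hochschild--Serre spectral sequence therefore gives an exact sequence, natural in $V$,
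\[
H^2(K, \Q/\Z(1)) \to H^2(V, \Q/\Z(1)) \to H(V)^G \to H^3(K, \Q/\Z(1)).
\]
The hypotheses make $H(Y)^G \to H(X)^G$ bijective. A diagram chase shows that $H^2(Y, \Q/\Z(1)) \to H^2(X, \Q/\Z(1))$ is onto. Since $\Br X$ is torsion, it is a quotient of the latter group by the Kummer sequence.
\end{proof}

\subsection{Hilbert irreducibility}\label{ss:HIT}

Let $U \subseteq \P^1_K$ be a nonempty open set. Each $t \in U(K)$ gives a map $G \to \pi_1(U)$, up to conjugacy. We use Hilbert's theorem in the following form \cite[Proposition 3.3.1 and Theorem 3.5.3]{Serre}. Given a finite quotient $\Pi$ of $\pi_1(U)$ and nonempty open sets $\Omega_v \subseteq \P^1(K_v)$ at finitely many places, there is a point $t \in U(K)$ lying in every $\Omega_v$ for which $G \to \Pi$ is onto.

\subsection{Anticanonical systems}\label{ss:class}

A \emph{weighted sextic} of dimension $m+1$ is a smooth hypersurface
\begin{equation}\label{eq:sextic}
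w^2 = z^3 + a(x_0, \ldots, x_m) z + b(x_0, \ldots, x_m)
\end{equation}
in $\P(1, \ldots, 1, 2, 3)$, where $\deg a = 4$ and $\deg b = 6$.

On a del Pezzo surface $Y$ of degree at least two, $-2K_Y$ is very ample. In degree one, $\bar Y$ is a weighted sextic and $-2K_Y$ is the class of $\mathcal{O}(2)$.

By Iskovskikh's classification \cite[\S\S 2.1 and 2.4]{IP}, a Fano threefold $Y$ over $\bar K$ is of one of the following types.
\begin{enumerate}[(a)]
\item The divisor $-K_Y$ is very ample.
\item The system $|{-K_Y}|$ defines a double cover $Y \to R \subseteq \P^N$, where $R$ is $\P^3$, a smooth quadric, or a smooth rational normal scroll.
\item $Y$ is a weighted sextic, and $-K_Y$ is the class of $\mathcal{O}(2)$.
\item $Y$ is the blow-up of a weighted sextic along a smooth curve of genus one, or the product of $\P^1$ with a del Pezzo surface of degree one.
\end{enumerate}
The system $|{-K_Y}|$ has base points exactly in case (d).

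\section{Pencils}\label{sec:pencils}

Throughout this section $Y$ has dimension $m + 1 \ge 2$. A \emph{node} is an ordinary double point.

\subsection{Existence}

\begin{defn}
A pencil of ample divisors on $Y$ is \emph{nodal} if its base scheme is smooth of codimension two and its geometric members have at worst nodes. It is \emph{simple} if, in addition, each singular member has exactly one node. It is \emph{almost simple} if it is nodal and each singular member has exactly one node, apart from at most two members with two nodes.
\end{defn}

Every member of a nodal pencil is smooth along the base locus. In characteristic zero, a general pencil in a very ample system is simple \cite[Chapter 2]{Voisin}.

\begin{lem}\label{lem:exist}
If $Y$ is a del Pezzo surface, then $|{-2K_Y}|$ contains a simple pencil defined over $K$. If $Y$ is a Fano threefold and $|{-K_Y}|$ has no base points, then $|{-K_Y}|$ contains an almost simple pencil defined over $K$.
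\end{lem}

\begin{proof}
Rational points are Zariski dense in a Grassmannian, so it is enough to treat a general pencil over $\bar K$. Its base scheme is smooth by Bertini's theorem. By \S\ref{ss:class}, there are two cases besides the very ample one.

Suppose $Y \to R$ is a double cover as in (b), and let $D$ be its smooth branch divisor. A general pencil of hyperplanes cuts out a simple pencil on $D$. If a hyperplane $h$ of this pencil is transverse to $R$, then the singular points of its preimage in $Y$ lie over those of $h \cap D$. So there is at most one, and it is a node. Transversality to $R$ is automatic when $R = \P^3$. When $R$ is a scroll, a tangent hyperplane contains one of its planes; such hyperplanes form a set of codimension at least two, which our pencil avoids. When $R$ is a quadric, exactly two hyperplanes of the pencil are tangent to $R$, and they are general points of the dual quadric. They touch $R$ outside $D$, and they are transverse to $D$ by biduality. The corresponding members have two nodes each.

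Suppose instead that $Y$ is given by \eqref{eq:sextic} and the system is $|\mathcal{O}(2)|$. Its members have equations $\lambda z = q(x)$. When $\lambda \ne 0$, the member is a double cover of $\P^m$. It is branched along a hyperplane section of the smooth divisor $D = \{w = 0\}$, which the system embeds. As before, in a general pencil such a member has at most one node. One member has $\lambda = 0$, with $q$ a general quadratic form. By Bertini's theorem it is smooth away from the point $x_0 = \ldots = x_m = 0$. At that point the $x_i$ are local coordinates on $Y$, so the member has a node.
\end{proof}

\subsection{Monodromy}

Let $X$ be a smooth member of a nodal pencil over $\C$, and let
\[
\Lambda = \ker\big(H_m(X) \to H_m(Y)\big).
\]
The map $H_m(X) \to H_m(Y)$ is onto by the Lefschetz hyperplane theorem for ample divisors. Choose a standard system of paths to the $r$ singular members. The $i$th one gives a set $\Delta_i \subset \Lambda$ of mutually orthogonal vanishing cycles, one for each node. By the Picard--Lefschetz formula \cite[Chapter 3]{Voisin}, the monodromy group $\Gamma$ is generated by transformations
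\begin{equation}\label{eq:PL}
T_i(\lambda) = \lambda \pm \sum_{\delta \in \Delta_i} \langle \lambda, \delta \rangle \delta, \qquad T_1 \cdots T_r = 1.
\end{equation}
The next fact is classical for hyperplane sections. We recall the proof because our divisors are only ample.

\begin{propn}\label{propn:generate}
The vanishing cycles generate $\Lambda$.
\end{propn}

\begin{proof}
Let $X'$ be another smooth member and let $Z = X \cap X'$. The Gysin sequence
\[
H_{m-1}(Z) \to H_m(X \setminus Z) \to H_m(X) \to H_{m-2}(Z)
\]
maps to the Gysin sequence
\[
H_{m-1}(X') \to H_m(Y \setminus X') \to H_m(Y) \to H_{m-2}(X').
\]
Since $Z$ is ample in $X'$, the map on first terms is onto and the map on last terms is injective. Hence each $\lambda \in \Lambda$ lifts to a class in $H_m(X \setminus Z)$ that dies in $Y \setminus X'$. Now the pencil maps $Y \setminus X'$ to $\C$ with nondegenerate critical points, and the family of members is locally trivial along $Z$. Up to homotopy, $Y \setminus X'$ is therefore obtained from $X \setminus Z$ by attaching an $(m+1)$-cell along each vanishing sphere. So the lift of $\lambda$ is a combination of these spheres.
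\end{proof}

\subsection{Local points}

\begin{lem}\label{lem:local}
Suppose $m \ge 2$. Let $(X_t)$ be a nodal pencil over $K$, let $U$ parametrize its smooth members, and let $W \subseteq Y(\A)$ be a box. There are a finite set of places $S$ and nonempty open sets $\Omega_v \subseteq U(K_v)$, for $v \in S$, such that $X_t(\A)$ meets $W$ whenever $t \in U(K)$ lies in every $\Omega_v$.
\end{lem}

\begin{proof}
Each geometric member is connected and normal, hence integral. Enlarge the set $S$ defining $W$ so that it contains the archimedean places and the pencil spreads out to a flat projective family over $\P^1_{O_{K,S}}$ with geometrically integral fibres. By the Lang--Weil estimates, after a further enlargement each fibre over $\P^1(\F_v)$, for $v \notin S$, has a smooth $\F_v$-point. Hensel's lemma gives $X_t(K_v) \ne \varnothing$ for all $t \in \P^1(K)$ and all $v \notin S$.

For $v \in S$, choose $P_v \in W_v$ outside the base locus and the singular members. The rational map $Y \dashrightarrow \P^1$ is smooth at $P_v$. It sends a small neighbourhood of $P_v$ in $W_v$ onto an open set $\Omega_v \subseteq U(K_v)$, which has the required property.
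\end{proof}

\section{Brauer-surjective double covers}\label{sec:covers}

Let $Y$ be a del Pezzo surface and let $s$ be a section of $\omega_Y^{-2}$ with smooth zero locus $B$. As $B$ is ample, it is geometrically connected. For $c \in K^\times$, the equation $w^2 = cs$ in the total space of $\omega_Y^{-1}$ defines a double cover $\pi_c : X_c \to Y$. Its canonical bundle is trivial and
\[
H^1(X_c, \mathcal{O}) = H^1(Y, \mathcal{O}) \oplus H^1(Y, \omega_Y) = 0,
\]
so $X_c$ is a K3 surface. This section shows that these surfaces see the whole Brauer--Manin set of $Y$.

\begin{thm}\label{thm:dP}
Let $Y$ be a del Pezzo surface over $K$. There is a section $s$ of $\omega_Y^{-2}$ with smooth zero locus such that
\[
Y(\A)^{\Br} = \overline{\bigcup_{c \in K^\times} \pi_c\big(X_c(\A)^{\Br}\big)}.
\]
Any $s$ will do for which $B$ is smooth and the Jacobian of $B$ has no $K$-rational point of order two.
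\end{thm}

The $2$-torsion of the Jacobian is $H^1(\bar B, \Z/2)$. We first check that the condition on $B$ can be met.

\begin{lem}\label{lem:branch}
There is a smooth curve $B \in |{-2K_Y}|$ over $K$ with $H^1(\bar B, \Z/2)^G = 0$.
\end{lem}

\begin{proof}
Take the simple pencil of Lemma \ref{lem:exist} and a smooth member $B$. Since $H_1(Y) = 0$, Proposition \ref{propn:generate} shows that the vanishing cycles generate $H_1(B)$. Let $x \in \Hom(H_1(B), \Z/2)$ be $\Gamma$-invariant. By \eqref{eq:PL}, we have $\langle \lambda, \delta \rangle x(\delta) = 0$ for all $\lambda \in H_1(B)$ and all vanishing cycles $\delta$. If $x(\delta) \ne 0$, then $\delta$ is nonzero modulo two, and unimodularity provides a $\lambda$ with $\langle \lambda, \delta \rangle$ odd. This is impossible, so $x = 0$.

By \S\ref{ss:HIT}, there is a smooth member over $K$ for which the image of $G$ acting on $H^1(\bar B, \Z/2)$ contains the image of $\Gamma$. This member has no nonzero invariant class.
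\end{proof}

Next we determine the classes fixed by the covering involution $\iota$. The link between the cohomology of a double cover and the $2$-torsion of its branch curve is well known; see \cite{Sko17}. We need it in the following form.

\begin{lem}\label{lem:involution}
Let $\pi : X \to Y$ be any of the covers $\pi_c$. Then $\pi^* : H(Y) \to H(X)$ is injective, and there is a $G$-equivariant injection
\[
H(X)^{\iota}/\pi^* H(Y) \hookrightarrow H^1(\bar B, \Z/2).
\]
\end{lem}

\begin{proof}
Put $A = \Q/\Z(1)$ and let $j : Y^\circ = Y \setminus B \to Y$ be the inclusion. There is an exact sequence of sheaves on $Y$,
\[
0 \to A \to \pi_* A \xrightarrow{\ p\ } j_! A' \to 0,
\]
where $A'$ is the twist of $A$ by the quadratic character of the cover of $Y^\circ$. On stalks over $Y^\circ$ we have $p(a, b) = a - b$. Since $Y^\circ$ is a smooth affine surface, $H^1_c(\bar{Y^\circ}, A') = 0$. This has two consequences. First,
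\[
0 \to H(Y) \xrightarrow{\ \pi^*\ } H(X) \xrightarrow{\ p\ } H^2_c(\bar{Y^\circ}, A')
\]
is exact. Second, the $2$-torsion subgroup of $H^2_c(\bar{Y^\circ}, A')$ is $H^2_c(\bar{Y^\circ}, \Z/2)$, because $A'$ is divisible and $A'[2] = \Z/2$.

The endomorphism $1 - \iota$ of $\pi_* A$ factors as $i \circ p$, where $i : j_! A' \to \pi_* A$ is given on stalks by $i(a) = (a, -a)$. We have $p \circ i = 2$. Moreover, the restriction of $i$ to $2$-torsion is the composite
\begin{equation}\label{eq:composite}
j_! \Z/2 \to \Z/2 \to A \to \pi_* A.
\end{equation}

Let $x \in H(X)^\iota$ and put $y = p(x)$. Then $i(y) = 0$, so $2y = 0$ and $y \in H^2_c(\bar{Y^\circ}, \Z/2)$. The last two arrows in \eqref{eq:composite} are injective on $H^2(\bar Y, -)$: the first of them because $H^1(\bar Y, A) = 0$, and the second by the above. Hence $y$ lies in
\[
\ker\big(H^2_c(\bar{Y^\circ}, \Z/2) \to H^2(\bar Y, \Z/2)\big).
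\]
Since $H^1(\bar Y, \Z/2) = 0$, this kernel is $H^1(\bar B, \Z/2)$. Thus $x \mapsto y$ induces the desired injection. It is equivariant because all the sheaves and maps are defined over $K$.
\end{proof}

\begin{propn}\label{propn:twist}
Suppose $H^1(\bar B, \Z/2)^G = 0$. Let $\p_1, \p_2$ be primes of good reduction for $X_1$ with distinct residue characteristics. If $c$ has odd valuation at both, then $\pi_c$ is Brauer-surjective.
\end{propn}

\begin{proof}
A choice of $\sqrt c$ identifies $\bar X_c$ with $\bar X_1$. If $\sigma \in G$ changes the sign of $\sqrt c$, then its action on $H(X_c)$ is its action on $H(X_1)$ composed with $\iota$.

Given a prime $\ell$, choose $i$ with $\p_i \nmid \ell$. The extension $K(\sqrt c)/K$ is ramified at $\p_i$, so some element $\sigma$ of an inertia group at $\p_i$ changes the sign of $\sqrt c$. By smooth and proper base change, $\sigma$ acts trivially on the $\ell$-primary part of $H(X_1)$. It therefore acts as $\iota$ on the $\ell$-primary part of $H(X_c)$. As $\ell$ was arbitrary,
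\[
H(X_c)^G \subseteq H(X_c)^\iota.
\]
Lemma \ref{lem:involution} and the hypothesis on $B$ now give $H(X_c)^G \subseteq \pi_c^* H(Y)$. Apply Lemma \ref{lem:HS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dP}]
Choose $s$ with $B$ as in Lemma \ref{lem:branch}, and let $W \subseteq Y(\A)$ be a box. The curve $B$ is geometrically integral, so after enlarging $S$ we have $B(K_v) \ne \varnothing$ for all $v \notin S$. Every $X_c$ contains a copy of $B$ and thus has points at these places.

For $v \in S$, choose $P_v \in W_v$ outside $B$. The value $s(P_v)$ is well defined in $K_v^\times/(K_v^\times)^2$. Choose $\p_1, \p_2 \notin S$ as in Proposition \ref{propn:twist}. Weak approximation provides $c \in K^\times$ with valuation one at $\p_1$ and $\p_2$, such that $c\,s(P_v)$ is a square for each $v \in S$. Every $P_v$ then lifts to $X_c(K_v)$, so $\pi_c(X_c(\A))$ meets $W$. Since $\pi_c$ is Brauer-surjective, Lemma \ref{lem:box} completes the proof.
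\end{proof}

\section{Brauer-surjective specializations}\label{sec:special}

We turn to threefolds. A smooth anticanonical divisor on a Fano threefold is a K3 surface, by adjunction and the Lefschetz theorem.

\begin{thm}\label{thm:fano}
Let $Y$ be a smooth Fano threefold over $K$ such that $|{-K_Y}|$ has no base points. There is a pencil $(X_t)_{t \in \P^1}$ in $|{-K_Y}|$, defined over $K$, such that
\[
Y(\A)^{\Br} = \overline{\bigcup_{t \in U(K)} X_t(\A)^{\Br}},
\]
where $U \subset \P^1$ parametrizes the smooth members. Any almost simple pencil will do.
\end{thm}

Fix an almost simple pencil, as provided by Lemma \ref{lem:exist}, and a smooth member $X$. The lattice $H_2(X)$ is even and unimodular, and every vanishing cycle has square $-2$. Dualizing $0 \to \Lambda \to H_2(X) \to H_2(Y) \to 0$ gives
\begin{equation}\label{eq:M}
0 \to H(Y) \to H(X) \to M \to 0, \qquad M = \Hom(\Lambda, \Q/\Z).
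\end{equation}
This is a sequence of $\pi_1(U)$-modules, and $\Gamma$ acts trivially on $H(Y)$. For $t \in U(K)$, restriction along $G \to \pi_1(U)$ recovers the $G$-modules $H(X_t)$ and $M_t = H(X_t)/H(Y)$.

The proof uses two facts about $\Gamma$, followed by an arithmetic bound.

\begin{lem}\label{lem:invariants}
We have $H(X)^\Gamma = H(Y)$.
\end{lem}

\begin{proof}
Each $\Delta_i$ is a basis of a primitive sublattice of $H_2(X)$. Indeed, if $\Delta_i = \{\delta, \delta'\}$, then a larger sublattice of the same rank would contain one of $\delta/2$, $\delta'/2$ and $(\delta + \delta')/2$. Their squares are $-1/2$, $-1/2$ and $-1$, and none of these is an even integer. The case of a single cycle is the same.

By unimodularity, for each $\delta \in \Delta_i$ there is a class $\lambda$ with $\langle \lambda, \delta \rangle = 1$ that is orthogonal to the rest of $\Delta_i$. Then $T_i \lambda - \lambda = \pm\delta$. So a $\Gamma$-invariant homomorphism $H_2(X) \to \Q/\Z$ kills every vanishing cycle. It kills $\Lambda$ by Proposition \ref{propn:generate}, and hence lies in $H(Y)$.
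\end{proof}

\begin{lem}\label{lem:free}
Some $\gamma \in \Gamma$ fixes no nonzero vector of $\Lambda \otimes \Q$.
\end{lem}

\begin{proof}
The space $V = \Lambda \otimes \Q$ is the orthogonal complement of $H^2(Y, \Q)$ in $H^2(X, \Q)$. The subspace $H^2(Y,\Q)$ is spanned by divisor classes and contains an ample one, so it is nondegenerate by the Hodge index theorem. Thus $V$ is nondegenerate. By \eqref{eq:PL}, a vector in $V^\Gamma$ is orthogonal to every vanishing cycle. These span $V$, so $V^\Gamma = 0$.

The $T_i$ attached to members with one node are reflections. Let $\Gamma_0$ be the group they generate. At most two of the $T_i$ remain, and the relation in \eqref{eq:PL} eliminates one of them. So $\Gamma$ is generated by $\Gamma_0$ and a single element $g$.

Choose $\gamma \in g\Gamma_0$ whose fixed space $F \subseteq V$ has least dimension. As $\gamma$ is an isometry, $(\gamma - 1)V = F^\perp$. Suppose one of the generating reflections $T$ has its vanishing cycle $\delta$ outside $F^\perp$. Then $\gamma\delta \notin F^\perp$ as well. If $\gamma T x = x$, then
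\[
(\gamma - 1)x = \mp\langle x, \delta \rangle \gamma\delta,
\]
which forces $\langle x, \delta \rangle = 0$ and $x \in F$. The fixed space of $\gamma T$ is thus $F \cap \delta^\perp \subsetneq F$, contrary to the choice of $\gamma$. Hence $\Gamma_0$ fixes $F$ pointwise. So does $\gamma$, and therefore $F \subseteq V^\Gamma = 0$.
\end{proof}

\begin{lem}\label{lem:exponent}
Let $S$ be a finite set of places. There are primes $\p_1, \p_2 \notin S$, a point $t_0 \in U(K)$ and an integer $N \ge 1$ such that
\[
N \cdot M_t^G = 0
\]
for every $t \in U(K)$ congruent to $t_0$ modulo both $\p_1$ and $\p_2$.
\end{lem}

\begin{proof}
Take $\gamma$ from Lemma \ref{lem:free} and a prime $\ell_0$ not dividing $\det(1 - \gamma \mid \Lambda)$. Then $\gamma$ fixes no nonzero element of $M[\ell_0]$. By \S\ref{ss:HIT}, there is a $t_0 \in U(K)$ such that some element of $G$ acts as $\gamma$ on $M_{t_0}[\ell_0]$.

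Enlarge $S$ so that $Y$ has a smooth projective model over $O_{K,S}$, the pencil extends to a smooth family of divisors over an open set $\mathcal{U} \subseteq \P^1_{O_{K,S}}$, and $t_0 \in \mathcal{U}(O_{K,S})$. By Chebotarev's theorem there are primes $\p_1, \p_2 \notin S$ whose Frobenius elements fix no nonzero element of $M_{t_0}[\ell_0]$. We may assume that their residue characteristics $p_1, p_2$ differ from each other and from $\ell_0$. Let $q_i$ be the norm of $\p_i$.

Let $X_i \subset Y_i$ be the reductions of $X_{t_0} \subset Y$ modulo $\p_i$. For $\ell \ne p_i$, let $P_i$ be the characteristic polynomial of geometric Frobenius on
\[
H^2(\bar X_i, \Q_\ell)/H^2(\bar Y_i, \Q_\ell).
\]
By Deligne's theorem \cite[Th\'eor\`eme 1.6]{Deligne}, applied to $X_i$ and $Y_i$, the polynomial $P_i$ has integer coefficients and does not depend on $\ell$.

Suppose $t \equiv t_0$ modulo $\p_i$. Then $X_t$ also has good reduction $X_i$. Since $\Lambda$ is torsion-free, the $\ell$-primary part of $M_t$ is $V_\ell/L_\ell$ for a $G$-stable lattice $L_\ell$ in
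\[
V_\ell = H^2(\bar X_t, \Q_\ell(1))/H^2(\bar Y, \Q_\ell(1)).
\]
Let $\Phi_i \in G$ be a geometric Frobenius element at $\p_i$. By smooth and proper base change, $q_i\Phi_i$ has characteristic polynomial $P_i$ on $V_\ell$ for all $\ell \ne p_i$. Thus $P_i(q_i\Phi_i) = 0$, and the integer $P_i(q_i)$ kills the $\ell$-primary part of $M_t^G$.

Now take $t = t_0$ and $\ell = \ell_0$. Then $\Phi_i$ does not have the eigenvalue $1$ on $L_\ell/\ell L_\ell \cong M_{t_0}[\ell_0]$, and so it does not have it on $V_\ell$. Hence $P_i(q_i) \ne 0$. Every prime $\ell$ differs from $p_1$ or from $p_2$, so we may take $N = |P_1(q_1) P_2(q_2)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Let $W \subseteq Y(\A)$ be a box. Take $S$ and $\Omega_v$ from Lemma \ref{lem:local}, and then $\p_1$, $\p_2$, $t_0$ and $N$ from Lemma \ref{lem:exponent}.

The group $H(Y)$ is an extension of the finite group $\Br \bar Y$ by the divisible group $D = \Pic \bar Y \otimes \Q/\Z$. In particular, $G$ acts on it through a finite quotient. Put $n = N \cdot \#\Br \bar Y$, and let $\Pi$ be the finite image of $\pi_1(U)$ acting on $H(Y) \oplus H(X)[n]$. By \S\ref{ss:HIT}, there is a $t \in U(K)$ such that
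\begin{enumerate}[(i)]
\item $t \in \Omega_v$ for all $v \in S$,
\item $t \equiv t_0$ modulo $\p_1$ and $\p_2$, and
\item $G \to \Pi$ is onto.
\end{enumerate}
By (i), $X_t(\A)$ meets $W$. By Lemmas \ref{lem:box} and \ref{lem:HS}, it remains to show that $H(X_t)^G \subseteq H(Y)$.

Let $x \in H(X_t)^G$. By (ii) we have $Nx \in H(Y)$, so $nx \in D$. As $D$ is divisible, we can write
\[
x = y + x', \qquad y \in D, \quad x' \in H(X_t)[n].
\]
Given $\gamma \in \Gamma$, condition (iii) provides a $\sigma \in G$ that acts trivially on $H(Y)$ and acts as $\gamma$ on $H(X_t)[n]$. Then
\[
\gamma x = y + \gamma x' = \sigma x = x.
\]
So $x$ is $\Gamma$-invariant, and it lies in $H(Y)$ by Lemma \ref{lem:invariants}.
\end{proof}

\section{Postlude: Rational points}\label{sec:points}

We now combine the two approximation theorems.

\begin{thm}\label{thm:main}
If every K3 surface over $K$ satisfies \eqref{eq:BM}, then so does every del Pezzo surface over $K$ and every smooth Fano threefold over $K$.
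\end{thm}

\begin{proof}
Under the hypothesis, $f(X(\A)^{\Br})$ lies in the closure of $Y(K)$ for every morphism $f : X \to Y$ from a K3 surface. Theorems \ref{thm:dP} and \ref{thm:fano} therefore settle all cases except the threefolds of type (d) in \S\ref{ss:class}.

Suppose $\bar Y$ is the product of $\P^1$ with a del Pezzo surface of degree one. The projection to the surface is the only extremal contraction of fibre type, so it descends to a morphism $Y \to Y'$ over $K$. Its relative anticanonical system maps $Y$ onto a conic $C$, and $Y \cong C \times Y'$. Conics satisfy the Hasse principle and weak approximation, and $Y'$ satisfies \eqref{eq:BM}. Hence $Y(K)$ is dense in $C(\A) \times Y'(\A)^{\Br}$, which contains $Y(\A)^{\Br}$.

Suppose $\bar Y$ is the blow-up of a weighted sextic. It has two extremal contractions, and only one of them is birational. So the blow-down descends to a morphism $\beta : Y \to Y'$ over $K$. The threefold $Y'$ is of type (c) and satisfies \eqref{eq:BM}. Let $W \subseteq Y(\A)^{\Br}$ be a box with $S \ne \varnothing$. Shrink the sets $W_v$ so that they avoid the exceptional divisor. The sets $\beta(W_v)$ then define a box in $Y'(\A)$ that meets $Y'(\A)^{\Br}$. It contains a rational point, which lifts to a rational point of $Y$ in $W$.
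\end{proof}

\begin{cor}\label{cor:ci}
Suppose every K3 surface over $K$ satisfies \eqref{eq:BM}. Let $Y \subset \P^N_K$ be a smooth complete intersection of dimension at least three and multidegree $(d_1, \ldots, d_k)$, where $\sum_i (d_i - 1) \le 3$. Then $Y(K)$ is dense in $Y(\A)$. In particular, all smooth cubic and quartic hypersurfaces of dimension at least three satisfy the Hasse principle and weak approximation.
\end{cor}

\begin{proof}
If $\dim Y = 3$, then $Y$ is Fano and $\Br Y = \Br K$ by \cite[Appendix A]{PV}. So Theorem \ref{thm:main} applies. If $\dim Y > 3$, take a simple pencil of hyperplane sections over $K$. By Lemma \ref{lem:local} and weak approximation on $\P^1$, each box meets $X_t(\A)$ for some smooth member $X_t$ over $K$. By induction on the dimension, it contains a point of $X_t(K)$.
\end{proof}

\begin{rmk}
The proofs use the hypothesis only for K3 surfaces whose Brauer classes all come from $Y$. For a cubic surface $Y = \{F = 0\}$, these are complete intersections $F = w^2 - cq = 0$ in $\P^4$, with one fixed quadratic form $q$. For a quartic threefold, they are quartic surfaces all of whose Brauer classes are constant. Thus, unconditionally, a smooth quartic threefold over $K$ violating the Hasse principle would contain a smooth quartic surface violating it with no Brauer--Manin obstruction.
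\end{rmk}

\begin{thebibliography}{99}

\bibitem{CC} A.~Cadoret and F.~Charles, \emph{A remark on uniform boundedness for Brauer groups}, arXiv:1801.07322.

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Points rationnels sur les fibrations}, in: Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud. 12, Springer, 2003.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{La descente sur les vari\'et\'es rationnelles}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980.

\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem{GLN} D.~Gvirtz, D.~Loughran and M.~Nakahara, \emph{Quantitative arithmetic of diagonal degree $2$ K3 surfaces}, arXiv:1910.06257.

\bibitem{Har94} D.~Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994), 221--260.

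\bibitem{Har97} D.~Harari, \emph{Fl\`eches de sp\'ecialisations en cohomologie \'etale et applications arithm\'etiques}, Bull. Soc. Math. France 125 (1997), 143--166.

\bibitem{HW} Y.~Harpaz and O.~Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016), 229--295.

\bibitem{IP} V.~A.~Iskovskikh and Yu.~G.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem{LQ} Z.~Li and Y.~Qin, \emph{On $p$-torsions of geometric Brauer groups}, with an appendix by V.~Ertl, arXiv:2406.19518.

\bibitem{MS} A.~Morgan and A.~N.~Skorobogatov, \emph{Hasse principle for intersections of two quadrics via Kummer surfaces}, preprint, 2024.

\bibitem{Ole} M.~Olechnowicz, \emph{Distribution of preperiodic points in one-parameter families of rational maps}, arXiv preprint, 2023.

\bibitem{PV} B.~Poonen and J.~F.~Voloch, \emph{Random Diophantine equations}, with appendices by J.-L.~Colliot-Th\'el\`ene and N.~M.~Katz, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. 226, Birkh\"auser, 2004.

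\bibitem{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.

\bibitem{Sko90} A.~N.~Skorobogatov, \emph{On the fibration method for proving the Hasse principle and weak approximation}, in: S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990.

\bibitem{Sko09} A.~N.~Skorobogatov, \emph{Diagonal quartic surfaces}, Oberwolfach Report 33/2009, 76--79.

\bibitem{Sko17} A.~N.~Skorobogatov, \emph{Cohomology and the Brauer group of double covers}, in: Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017.

\bibitem{Voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem{Zyw} D.~Zywina, \emph{Families of abelian varieties and large Galois images}, arXiv:1910.14174.

\end{thebibliography}

\end{document}
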